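\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Op}{O_\prec}
\newcommand{\diff}[1]{\,\mathrm{d}#1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Weak approximation of the stochastic heat flow]
{Duality and weak approximation of the critical two-dimensional
stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{SPDE, stochastic heat flow, directed polymer, finite element
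method, backward Euler, weak convergence, renormalization, duality}
\subjclass[2020]{60H15, 60H35, 60H07, 65C30, 82B44}

\begin{abstract}
We consider the heat equation in the plane with multiplicative space-time
white noise of critical strength. Its solution, the stochastic heat flow, is
not a function of the noise and can be approximated only in law. We prove
that standard discretizations converge weakly with order two in space and
order one in time, up to a logarithmic factor, provided that the variance of
the discrete noise is renormalized accurately. These are the orders of the
equation without noise.

The result covers the mass lumped finite element method with backward Euler
timestepping, and the directed polymer, for which the error after $N$ steps
is $O(N^{-1}\log^cN)$. Test functions may involve several times and may grow
polynomially. We also show that the order is optimal, that a logarithmic
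factor cannot be avoided, and that the accurate renormalization is necessary.
The proof rests on a short distance expansion of products of numerical
solutions in a dual Sobolev-Malliavin norm.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

If the solution of a parabolic stochastic partial differential equation has
spatial regularity $r\in(0,1]$, then a discretization with mesh size $h$ and
time step $k$ typically converges strongly with rate $h^r+k^{r/2}$ and weakly
with twice this order. Both orders vanish as $r\to0$. The purpose of this
paper is to determine what happens at this end point for the basic equation
with multiplicative space-time white noise,
\begin{equation}\label{eq:SHE}
  \partial_tu=\tfrac12\Delta u+\beta u\dot W,\qquad t>0,\ x\in\R^2.
\end{equation}
The equation is critical under scaling, and neither It\=o calculus nor the
theories of subcritical singular equations apply to it. Caravenna, Sun, and
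Zygouras \cite{CSZ} proved that its lattice approximation by directed polymers
converges in law, if $\beta$ tends to zero within a critical window
parametrized by $\vartheta\in\R$. The limit is a non-Gaussian process of random
measures $Z^\vartheta$, the \emph{critical stochastic heat flow}. It is
independent of the white noise that drives the approximations \cite{CD,GT}, so
that there is no strong convergence.

We show that the weak order is nevertheless that of the deterministic heat
equation. Let $k=1/N$, let the mesh size be proportional to $h=\sqrt k$, and
consider
\begin{equation}\label{eq:scheme}
  U_{n+1}=P\big((1+\xi_n)U_n\big).
\end{equation}
Here $P$ is one step of a positivity preserving scheme for the heat equation
and the $\xi_n(x)$ are independent centered random variables with variance
$\sigma^2$. Our main examples are the mass lumped finite element method with
semi-implicit Euler-Maruyama timestepping, and the directed polymer. Let $R_N$
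be the expected number of collisions in $N$ steps of two independent random
walks with transition operator $P$ and a common starting point, so that
$R_N\sim c_\mu\log N$ for a constant $c_\mu$. We choose
\begin{equation}\label{eq:tuningintro}
  \sigma^{-2}=R_N-c_\mu\vartheta .
\end{equation}
Our main result, Theorem~\ref{thm:main}, states that
\begin{equation}\label{eq:mainintro}
  \big|\E\varphi(\mathbf Z^N)-\E\varphi(\mathbf Z^\vartheta)\big|
  \le C\,\frac{(\log N)^c}{N}.
\end{equation}
The vector $\mathbf Z^N$ consists of smooth spatial averages of solutions of
\eqref{eq:scheme} over finitely many time intervals, $\mathbf Z^\vartheta$ is
the corresponding vector for the flow, and $\varphi$ has four derivatives of
polynomial growth. In particular, all moments converge with this rate.

The estimate is sharp in two respects. For every $P$ there is a noise for
which \eqref{eq:mainintro} fails if $c<\frac52$. Moreover, an error $\eta$ in
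\eqref{eq:tuningintro} produces a weak error of at least the order $|\eta|$, as
soon as this dominates the right-hand side of \eqref{eq:mainintro}. The
customary choice $\sigma^2=(1+\vartheta/\log N)/R_N$, which has the same
limit, therefore converges in general no faster than $1/\log N$.

Weak rates for equations with multiplicative noise were obtained in
\cite{Deb,CJK,BD}, among other works, for solutions that are functions of the
noise. For \eqref{eq:SHE}, convergence of the second, the third, and all
moments was proved in \cite{BC}, \cite{CSZ19}, and \cite{GQT}, respectively.
The moments grow too fast for the usual criteria to determine the law, and
convergence in law is due to \cite{CSZ}. Tsai \cite{Tsai} characterized the
flow by axioms and obtained it from mollified noise. Convergence has since
been proved for polymers in continuous time \cite{Sur} and for a large class
of linear flows \cite{DHP}. These convergence theorems are qualitative. We are
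not aware of an earlier rate of convergence for the law of any approximation
of the flow.

Our starting point is the duality method of Andersson, Kruse, and Larsson
\cite{AKL}, which builds on \cite{CKL,Kruse}. They linearize the weak error
and measure the difference of two solutions in a dual Sobolev-Malliavin norm.
If the test variables have Malliavin derivatives that are bounded in time,
then a stochastic integral is controlled in this norm by the $L^1$-norm of its
integrand instead of the $L^2$-norm. They remark that the dual spaces
accommodate additive white noise in the plane, and they explain why their
Gronwall argument breaks down for linear multiplicative noise. We use a
discrete version of their inequality, Lemma~\ref{lem:dual}, but no Gronwall
argument. Instead we compare two schemes, as in \cite{CSZ}, and exchange them
one time layer after the other, as in \cite{Tsai}.

The order can be understood by counting. There are about $k^{-2}$ relevant
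noise variables and, up to logarithms, each changes $\mathbf Z^N$ by $k$. Terms
of third order in one variable thus contribute $k$ in total. Terms of second
order contribute $O(1)$, and we must show that those of the two schemes cancel
up to $O(k)$, also in the presence of the nonlinear factor $\varphi''$. The key
is Theorem~\ref{thm:product}. Roughly speaking, it says that in the dual norm
\[
  U_n(x)U_n(x')=\psi(x-x')\,U_n\big(\tfrac{x+x'}2\big)^2+O\big(k+|x-x'|^2\big),
\]
up to logarithms, where $\psi$ is the deterministic bound state of two
particles. The cancellation then reduces to an algebraic identity, which holds
because \eqref{eq:tuningintro} gives the two bound states the same energy up
to a negligible error. Renormalization by the binding energy is classical for
point interactions in the plane \cite{AGHH,BC}, and formal expansions of this
kind are known in physics as operator product expansions, see, e.g.,
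\cite{BP}.

Section~\ref{sec2} contains the assumptions and some random walk estimates. In
Section~\ref{sec3} we prove the duality inequality, moment bounds for the
scheme, and the expansion of products. Section~\ref{sec4} is devoted to the
main theorem and the lower bounds. In Section~\ref{sec5} we verify the
assumptions for the finite element method and the polymer. From the theory of
the stochastic heat flow we use only \cite[Theorems~1.1 and~1.2]{CSZ}, and
only to identify the limit.

\section{Setting and preliminaries}\label{sec2}

\subsection{Analytic preliminaries}\label{sec2:1}
We fix an integer $T\ge1$ and $\vartheta\in\R$, and we write
\[
  k=1/N,\qquad h=\sqrt k,\qquad L=\log N,\qquad t_n=nk,\qquad
  w(x)=(1+|x|)^{-3}.
\]
All statements concern sufficiently large $N$. The symbol $\lesssim$ hides a
constant that is independent of $N$, of time indices, and of points in space.

\begin{assumption}\label{as:mu}
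The probability measure $\mu$ on $\R^2$ is symmetric, has finite moments of
all orders, and has the identity as covariance matrix. The differences of
points in its support generate a lattice $\Lambda$.
\end{assumption}

Let $|\Lambda|$ be the area of a cell of $\Lambda$ and fix $e_0$ in the support
of $\mu$. The grid at time $t_n$ is $\Lambda_n=h(ne_0+\Lambda)$. It depends only
on the parity of $n$ and has cell area $v=k|\Lambda|$. For functions on a grid
we set $\langle u,u'\rangle=v\sum_xu(x)u'(x)$. The symmetric operator
\[
  (Pu)(x)=\sum_e\mu(e)u(x+he)
\]
acts on functions on $\R^2$ and maps functions on $\Lambda_n$ to functions on
$\Lambda_{n\pm1}$. We denote the kernel of $P^l$ by $p_l(x)=\mu^{*l}(x/h)$, and
we put
\[
  q_l=p_{2l},\qquad R_N=\sum_{l=1}^Nq_l(0),\qquad
  \Gamma(x)=\sum_{l\ge1}e^{-xl}q_l(0),\qquad c_\mu=\frac{|\Lambda|}{4\pi}.
\]
We use the local limit theorem \cite[Theorem~22.1]{BR}, whose first Edgeworth
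term vanishes by symmetry, in the following form. With
$\bar p_l(x)=|\Lambda|(2\pi l)^{-1}e^{-|x|^2/(2lk)}$ it holds, for every
$s\ge0$, that
\begin{equation}\label{eq:llt}
  |p_l(x)-\bar p_l(x)|\lesssim l^{-2}\big(1+|x|/\sqrt{lk}\big)^{-s},
  \qquad l\ge1,\ x\in\Lambda_l .
\end{equation}
In particular $0<q_l(0)=c_\mu/l+O(l^{-2})$, so that $R_N=c_\mu L+O(1)$. Let
$\lambda=e^{\vartheta-\gamma}$, where $\gamma$ is Euler's constant. Summation
gives
\begin{equation}\label{eq:Gamma}
  \Gamma(x)=c_\mu\log\tfrac1x+O(1),\quad 0<x\le2;\qquad
  \Gamma(\lambda k)=R_N-c_\mu\vartheta+O(kL).
\end{equation}
We also need that, for $x,x'\in\Lambda_n$, $r=x-x'$, and $y=\frac12(x+x')$,
\begin{equation}\label{eq:grad}
  \sum_z\big(p_l(x-z)-p_l(x'-z)\big)^2\big(lk+|z-y|^2\big)\lesssim|r|^2/l,
  \qquad l\ge1 .
\end{equation}
If $|r|^2\ge lk$, this follows by estimating the two kernels separately. If
$0<|r|^2<lk$, then $|r|\gtrsim h$ and \eqref{eq:llt} bounds their difference by
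a multiple of $|r|(lk)^{-1/2}l^{-1}(1+|z-y|/\sqrt{lk})^{-s}$.

To pass between different grids we use band limited kernels. Fix $\delta>0$ so
small that the closed ball of radius $2\delta$ contains no nonzero point of the
dual lattice of $\Lambda$, and that the characteristic function satisfies
$0<\hat\mu(\omega)\le e^{-|\omega|^2/4}$ for $|\omega|\le\delta$. When two
measures are compared, we take one $\delta$ for both. For
$h\lesssim\rho\lesssim1$ we write $K\in\K(\rho)$ if $K$ is a real even Schwartz
function such that $\hat K(\omega)=0$ for $|\omega|\ge\delta/h$ and
\[
  |K(x)|\lesssim\rho^{-2}(1+|x|/\rho)^{-s}\quad\text{for every }s\ge0 .
\]
For a grid function $u$ we define $K\star u(y)=v\sum_xK(y-x)u(x)$, $y\in\R^2$.
Then $(PK)\star u=P(K\star u)=K\star Pu$. If $\Phi$ is a polynomial times a
product of one or two translates of such kernels, then Poisson's summation
formula gives
\begin{equation}\label{eq:poisson}
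  v\sum_{x\in x_0+h\Lambda}\Phi(x)=\int_{\R^2}\Phi(x)\diff x,
  \qquad x_0\in\R^2 .
\end{equation}
If $K\in\K(h)$ has integral one, then \eqref{eq:poisson} and Taylor's formula
show that
\begin{equation}\label{eq:consistent}
  |K\star u-u|\lesssim k\|u\|_{C^2_{\mathrm b}},\qquad
  |K\star u-u|\lesssim kw\quad\text{for Schwartz functions }u.
\end{equation}

\subsection{Stochastic preliminaries}\label{sec2:2}
A \emph{site} is a pair $z=(n,x)$ with $n\in\Z$ and $x\in\Lambda_n$. The sites
with a given $n$ form a \emph{layer}.

\begin{assumption}\label{as:noise}
For each $N$ the random variables $\xi_z=\xi_n(x)$ are independent,
identically distributed, and centered, with variance $\sigma^2$. Moreover,
\begin{enumerate}[\upshape(i)]
\item $\limsup_{N\to\infty}\sigma^{-p}\E|\xi_z|^p<\infty$ for every $p\ge2$,
\item $\sigma^{-2}=R_N-c_\mu\vartheta+O(kL)$.
\end{enumerate}
\end{assumption}

We do not require $1+\xi_z\ge0$, so that Gaussian increments are allowed. For a
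random variable $X$ and a number $A>0$ we write $X\prec A$, or $X=\Op(A)$, if
for every $p<\infty$ there are $C,c,N_0$ such that
\[
  \|X\|_p:=\|X\|_{L^p(\Omega)}\le CL^cA,\qquad N\ge N_0,
\]
with the same uniformity as for $\lesssim$. By the inequalities of H\"older and
Minkowski such bounds can be multiplied and summed. The notation is also used
for deterministic $X$.

The bound state of two particles is the even function
\[
  \psi(r)=\sigma^2\sum_{l\ge1}e^{-\lambda lk}q_l(r),\qquad r\in h\Lambda .
\]
By \eqref{eq:Gamma} and Assumption~\ref{as:noise}~(ii),
\begin{equation}\label{eq:psi0}
  0\le\psi(r)\le\psi(0)=1+O(k).
\end{equation}
This is the only place where the full accuracy of (ii) enters. For
$K,K'\in\K(\rho)$, and with $\alpha(\omega)=e^{-\lambda k}\hat\mu(h\omega)^2$, we
define
\begin{equation}\label{eq:form}
\begin{split}
  [K,K']&=v^2\sum_{x,x'\in\Lambda_n}K(y-x)K'(y-x')\psi(x-x')\\
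  &=v\sum_r\psi(r)\,(K*K')(r)
  =\frac{v\sigma^2}{(2\pi)^2}\int_{\R^2}\hat K\hat K'
   \frac{\alpha}{1-\alpha}\diff\omega .
\end{split}
\end{equation}
Here we used \eqref{eq:poisson} for fixed $r=x-x'$. The form is symmetric,
independent of $n$ and $y\in\R^2$, and satisfies $|[K,K']|\lesssim1$. In the
same way, since $K$, $K'$, and $\psi$ are even,
\begin{equation}\label{eq:odd}
  \sum_{x,x'\in\Lambda_n}K(y-x)K'(y-x')\psi(x-x')\,(x+x'-2y)=0 .
\end{equation}

Second moments are governed by the renewal kernel
\[
  B_0=\one_{\{0\}},\qquad B_l=\sigma^2\sum_{j=1}^lp_j^2*B_{l-j},\qquad
  b_l=\sum_zB_l(z),
\]
where $*$ between grid functions denotes the unweighted convolution sum.

\begin{lemma}\label{lem:renewal}
Let $\sigma^{-2}=R_N+O(1)$. For $1\le l\le TN$ and $s\ge2$ it holds that
\[
  \sum_{j=0}^{TN}b_j\lesssim L,\qquad b_l\lesssim L/l,\qquad
  \sum_zB_l(z)|z|^s\lesssim b_l .
\]
\end{lemma}

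\begin{proof}
The number $b_l$ is the sum of $\prod_i\sigma^2q_{l_i}(0)$ over all
compositions $l=l_1+\dots+l_j$. For a large constant $\zeta$ we have
$\sigma^{-2}-\Gamma(\zeta k)\ge1$ by \eqref{eq:Gamma}. Hence
$\sum_le^{-\zeta lk}b_l=(1-\sigma^2\Gamma(\zeta k))^{-1}\le\sigma^{-2}$, which
gives the first bound. Multiplying each term of $b_l$ by $l=\sum_il_i$ we get
\[
  lb_l=\sum_{i+j+i'=l}b_i\,\sigma^2jq_j(0)\,b_{i'}
  \lesssim\sigma^2L^2\lesssim L .
\]
Finally, $B_l/b_l$ is a mixture of laws of sums of independent centered
vectors with laws $p_{l_i}^2/q_{l_i}(0)$. Their $L^s$-norms are
$O(\sqrt{l_ik})$ by \eqref{eq:llt}, and $\sum_il_ik\le T$. The
Marcinkiewicz-Zygmund inequality gives the last bound.
\end{proof}

\subsection{The stochastic heat flow and its approximation}\label{sec2:3}
Let $f,g$ be Schwartz functions. If $U$ solves \eqref{eq:scheme} for $n\ge a$
with $U_a=f$ on $\Lambda_a$, then we define
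\[
  Z^N_{t_a,t_n}(f,g)=\langle U_n,g\rangle .
\]
The \emph{reference scheme} is the Gaussian directed polymer. Here $\mu$ is
uniform on $\{(\pm\sqrt2,0),(0,\pm\sqrt2)\}$, so that $|\Lambda|=4$ and
$c_\mu=1/\pi$. The variables $1+\xi_z$ are lognormal with mean one and
$\sigma^{-2}=R_N-\vartheta/\pi$.

By \cite[Theorem~1.1]{CSZ}, if $\sigma^2=R_N^{-1}(1+(\vartheta+o(1))/L)$, then
the diffusively rescaled point-to-point partition functions of this polymer
converge in finite-dimensional distributions, for the vague topology, to random
measures $\mathcal Z^\vartheta_{s,t}$ on $\R^2\times\R^2$. We use the
normalization
\[
  Z^\vartheta_{s,t}(f,g)
  =4\iint f(\sqrt2x)\,g(\sqrt2y)\,
   \mathcal Z^\vartheta_{s,t}(\mathrm dx,\mathrm dy),
\]
for which $\E Z^\vartheta_{s,t}(f,g)=\int g\,e^{(t-s)\Delta/2}f\diff x$ by
\cite[Theorem~1.2]{CSZ}.

\section{Discrete Malliavin calculus}\label{sec3}

Assumptions~\ref{as:mu} and~\ref{as:noise} hold throughout this section. Since
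$P$ is symmetric, all results apply equally to the scheme run backward in
time.

\subsection{Duality}\label{sec3:1}
Let $G$ be a function of the noise and possibly of further independent random
variables. We denote by $G^z$ the result of replacing $\xi_z$ by an independent
copy $\xi_z'$, and we put $D_zG=G-G^z$. For a set $\Ss$ of sites we define
\[
  \|G\|_{\M^{1,p,\infty}(\Ss)}=\|G\|_p+k^{-1}\sup_{z\in\Ss}\|D_zG\|_p .
\]
This is a discrete analog of the norm of $\M^{1,p,\infty}$ in \cite{AKL}, with
a supremum over space as well as time. The next lemma corresponds to the dual
Burkholder inequality of that paper.

\begin{lemma}\label{lem:dual}
For $z\in\Ss$ let $\eta_z$ be a centered function of $\xi_z$ and let $\Phi_z$
be a function of the other variables. Then
\[
  \Big|\E\Big[G\sum_{z\in\Ss}\eta_z\Phi_z\Big]\Big|
  \le\|G\|_{\M^{1,2,\infty}(\Ss)}\;k\sum_{z\in\Ss}\|\eta_z\Phi_z\|_2 .
\]
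\end{lemma}

\begin{proof}
Since $G^z\Phi_z$ is independent of $\xi_z$, we have
$\E[G\eta_z\Phi_z]=\E[(D_zG)\eta_z\Phi_z]$. Now apply the Cauchy-Schwarz
inequality.
\end{proof}

We call $G$ \emph{regular of size $A$ on $\Ss$} if $G\prec A$ and
$D_zG\prec kA$ for $z\in\Ss$. If $G$ is regular of size one and $X\prec A$ does
not depend on the noise in $\Ss$, then $GX$ is regular of size $A$ on $\Ss$.

\subsection{Regularity of the numerical solution}\label{sec3:2}
We show that all pointwise moments grow at most like powers of $L$. The
expansion in collisions used below comes from \cite{CSZ19,GQT}, and its
reduction to a sum over times follows the approach of \cite{CSZ19,CZ,LZ}.
Related and more precise estimates for the nearest neighbor polymer are found
in \cite{CN,CNZ}. We give a proof, since we need general $\mu$ and weights of
either sign.

\begin{proposition}\label{prop:moments}
Let $U$ solve \eqref{eq:scheme} for $a\le n\le a+TN$, where $U_a$ is
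independent of the layers used. If $U_a(x)\prec1$, then $U_n(x)\prec1$. If
$U_a$ is the restriction of a function from a bounded subset of the Schwartz
space, then $U_n(x)\prec w(x)$.
\end{proposition}

\begin{proof}
Let $p$ be even and let $X=(X^1,\dots,X^p)$ consist of independent random walks
with transition operator $P$, started at $x$. We denote their expectation by
$\mathrm E$. For $\mathbf x=(x_1,\dots,x_p)$ let $\nu(\mathbf x)$ be the number
of pairs $\{i,j\}$ with $x_i=x_j$, and let
$\mathfrak w(\mathbf x)=\E\prod_i(1+\xi_n(x_i))$. By
Assumption~\ref{as:noise}~(i),
\[
  0\le\mathfrak w\le(1+\sigma^2\nu)\big(1+C\sigma^3\one_{\{\nu\ge2\}}\big).
\]
Iteration of \eqref{eq:scheme} gives
\[
  \E U_n(x)^p\le\sup_y\|U_a(y)\|_p^p\;
  \mathrm E\prod_{l=1}^{n-a}\mathfrak w(X_l).
\]

We apply H\"older's inequality with exponents $1+\sigma^2$ and $1+\sigma^{-2}$
to the two factors in the bound of $\mathfrak w$. The second factor leads to
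$\mathrm E\prod_l(1+C\sigma\one_{\{\nu(X_l)\ge2\}})$. From any starting point
the probability of $\nu(X_l)\ge2$ is $O(l^{-2})$. Expanding the product and
using the Markov property, we bound this expectation by
$\sum_j(C\sigma)^j\le2$. For the first factor we use
$(1+\sigma^2\nu)^{1+\sigma^2}\le1+\bar\sigma^2\nu$ with
$\bar\sigma^2=\sigma^2+2\sigma^4$. It thus remains to show that
\begin{equation}\label{eq:pairs}
  \mathrm E\prod_{l=1}^{TN}\big(1+\bar\sigma^2\nu(X_l)\big)\prec1 .
\end{equation}

We expand the product into a sum over increasing sequences of times, each
marked with a colliding pair, and we group each sequence into maximal runs with
the same pair. Let $n_j\ge0$ be the duration of the $j$th run and $u_j\ge1$ the
gap before it. Given the first collision of a run of duration $n$, the run has
total weight $\varrho(n)$, where
\[
  \sum_{n\ge0}e^{-xn}\varrho(n)=\big(\bar\sigma^{-2}-\Gamma(x)\big)^{-1}.
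\]
For $j\ge2$ the $j$th pair contains a walk that does not belong to the previous
pair. This walk is unconstrained during the last $u_{j-1}+n_{j-1}+u_j$ steps
before the $j$th run. Conditioning on everything else, we see that the first
collision of this run costs a factor of at most $C/(u_{j-1}+n_{j-1}+u_j)$. For
the first run the factor is $C/u_1$. We apply these bounds from the last run to
the first, and we insert the factor
$e^{\zeta T}\prod_je^{-\zeta k(u_j+n_j)}\ge1$, where $\zeta$ is a large
constant.

Since $\bar\sigma^{-2}=R_N+O(1)$, we have
$\bar\sigma^{-2}-\Gamma(x)\ge\frac12c_\mu\log(x/k)$ for $\zeta k\le x\le2$. Put
$\ell(u)=\log(\zeta+1/(uk))\ge2$. For $u\ge1$ we get, with constants
independent of $\zeta$,
\[
  \sum_{n\ge0}\frac{e^{-\zeta kn}\varrho(n)}{u+n}
  \le2\int_0^1\sum_{n\ge0}e^{-x(u+n)-\zeta kn}\varrho(n)\diff x
  \lesssim\int_0^1\frac{e^{-xu}\diff x}{\log(\zeta+x/k)}
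  \lesssim\frac1{u\ell(u)}.
\]
In the last step we used
$\ell(u)\le(1+\log_+\frac1{xu})\log(\zeta+x/k)$. After summing over the
durations and the pairs, we find that the left-hand side of \eqref{eq:pairs} is
at most
\[
  1+Ce^{\zeta T}\sum_{u=1}^{TN}\frac1u\sum_{j\ge0}(\mathcal T^j1)(u),\qquad
  (\mathcal T\phi)(u)=C_1\sum_{u'\ge1}
  \frac{e^{-\zeta ku'}\phi(u')}{(u+u')\,\ell(u+u')},
\]
where $C_1\ge1$ does not depend on $\zeta$.

We test $\mathcal T$ on $\ell^A$ with $A=8C_1$. For $u'\le u$ we use
$\ell(u+u')\ge\frac12\ell(u)$ and $\ell(u')\le\ell(u)(1+\log\frac u{u'})$. For
$u'>u$ we use $\ell(u+u')\ge\frac12\ell(u')$, compare with an integral, and
note that $e^{-\zeta ks}/s\le1/(s(1+\zeta ks))=-\ell'(s)$. This yields
\[
  (\mathcal T\ell^A)(u)\le2C_1\Big(\frac1{\log\zeta}
  \int_0^1\big(1+\log\tfrac1y\big)^A\diff y+\frac1A\Big)\ell(u)^A
  \le\tfrac12\ell(u)^A,
\]
if $\zeta$ is large enough. Hence $\sum_j\mathcal T^j1\le2\ell^A\lesssim L^A$.
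This proves \eqref{eq:pairs} and the first assertion.

If $U_a=f$ is a Schwartz function, then Lemma~\ref{lem:renewal} gives
\begin{equation}\label{eq:second}
  \E U_n(x)^2=\sum_{l=0}^{n-a}\big(B_l*(P^{n-a-l}f)^2\big)(x)
  \lesssim L(1+|x|)^{-s}
\end{equation}
for every $s$. The second assertion now follows from
$\E|U|^p\le\|U\|_2\|U\|_{2p-2}^{p-1}$.
\end{proof}

\subsection{Products in the dual norm}\label{sec3:3}
The following theorem is the central tool of the paper. When tested against a
regular random variable, a symmetric local quadratic expression in the solution
is a deterministic multiple of a local average of its square.

\begin{theorem}\label{thm:product}
Let $U,U'$ solve \eqref{eq:scheme} with the same noise, starting at the indices
$a\ge a'$ from functions $f,f'$ in a bounded subset of the Schwartz space. Let
$a\le n\le a'+TN$ and $\tau=(n-a+1)k$. Let $G$ be regular of size one on the
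layers $a',\dots,n-1$, let $J\in\K(h)$ have integral one, and put
$Q(y)=\E[G\,J\star(U_nU_n')(y)]$.
\begin{enumerate}[\upshape(i)]
\item For $a\le j\le n$ and $y\in\Lambda_j$,
\[
  \E\big[GU_j(y)U_j'(y)\big]=Q(y)+\Op\big((n-j+1)k/\tau\big).
\]
\item For $K,K'\in\K(\rho)$ and $y\in\R^2$,
\begin{multline*}
  \tfrac12\E\big[G\big((K\star U_n)(K'\star U_n')
  +(K'\star U_n)(K\star U_n')\big)(y)\big]\\
  =[K,K']\,Q(y)+\Op(\rho^2/\tau).
\end{multline*}
\end{enumerate}
\end{theorem}

\begin{proof}
We first derive a closed equation for $F_j(x,x')=\E[GU_j(x)U_j'(x')]$, where we
set $U_j=f$ for $a'\le j\le a$. The difference
\[
  (1+\xi_j(x))(1+\xi_j(x'))-1-\sigma^2\one_{\{x=x'\}}
\]
equals $\xi_j(x)(1+\xi_j(x'))+\xi_j(x')$ if $x\ne x'$, and it is a centered
function of $\xi_j(x)$ if $x=x'$. By Lemma~\ref{lem:dual},
Proposition~\ref{prop:moments}, and $Pf=f+O(k)$, we obtain, for $a'\le j<n$,
\[
  F_{j+1}=(P\otimes P)\big((1+\sigma^2\one_{\{j\ge a,\,x=x'\}})F_j\big)+e_{j+1},
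  \qquad\|e_{j+1}\|_\infty\prec k .
\]
Put $u_j(x)=F_j(x,x)$ for $j\ge a$ and $u_j=0$ for $j<a$. Iteration gives
\begin{equation}\label{eq:duhamel}
  F_j(x,x')=F^0_j(x,x')
  +\sigma^2\sum_{l\ge1}\sum_zp_l(x-z)p_l(x'-z)u_{j-l}(z),
\end{equation}
where
\[
  F_j^0=\E[G]\,P^{j-a'}f\otimes P^{j-a'}f'
  +\sum_{l=0}^{j-a'-1}(p_l\otimes p_l)*e_{j-l}.
\]

We next show that $F_j^0$ and $u_j$ are close to smooth functions. Define
$\bar F^0_j$ on $\R^4$ by omitting the term $l=0$ and replacing $p_l$ by
$\bar p_l$. The lattice $\ell^1$-norms of the derivatives of
$\bar p_l\otimes\bar p_l$ of order at most two are $O(1/(lk))$. Those of
$p_l\otimes p_l-\bar p_l\otimes\bar p_l$ and of
$\bar p_{l+1}\otimes\bar p_{l+1}-\bar p_l\otimes\bar p_l$ are $O(1/l)$, the
former by \eqref{eq:llt}. Since $\sum_{l\le TN}1/l\lesssim L$, it follows that
\begin{equation}\label{eq:F0}
  \|F_j^0-\bar F_j^0\|_\infty\prec k,\qquad
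  \|\bar F_j^0\|_{C^2_{\mathrm b}}\prec1,\qquad
  \|\bar F_{j}^0-\bar F_{j-1}^0\|_\infty\prec k .
\end{equation}
On the diagonal, \eqref{eq:duhamel} is a renewal equation with the solution
\[
  u_j(x)=\sum_{l=0}^{j-a}\sum_zB_l(z)F^0_{j-l}(x-z,x-z).
\]
Define $\bar u_j$ on $\R^2$ by the same formula with $\bar F^0$ in place of
$F^0$. For $j>a$, Lemma~\ref{lem:renewal} and \eqref{eq:F0} give
$\|\bar u_j-\bar u_{j-1}\|_\infty\prec k+b_{j-a}\prec1/(j-a)$. Consequently,
\begin{equation}\label{eq:ubar}
  \|u_j-\bar u_j\|_\infty\prec k,\qquad
  \|\bar u_j\|_{C^2_{\mathrm b}}\prec1,\qquad
  \|\bar u_n-\bar u_{n-l}\|_\infty\prec lk/\tau,\quad l\ge1 .
\end{equation}
The last bound follows by summation if $l\le(n-a)/2$ and from the second bound
otherwise. By \eqref{eq:consistent} we have $Q=J\star u_n=\bar u_n+\Op(k)$, and
(i) follows.

For (ii) let $x,x'\in\Lambda_n$, $r=x-x'$, and $\bar x=\frac12(x+x')$. The
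function $\kappa_l(z)=(p_l(x-z)-p_l(x'-z))^2$ is symmetric about $\bar x$ and
has total mass $2(q_l(0)-q_l(r))$. By \eqref{eq:duhamel} and \eqref{eq:F0},
\begin{multline*}
  u_n(x)+u_n(x')-F_n(x,x')-F_n(x',x)\\
  =\sigma^2\sum_{l\ge1}\sum_z\kappa_l(z)u_{n-l}(z)+\Op(k+|r|^2).
\end{multline*}
We replace $u_{n-l}(z)$ by $e^{-\lambda lk}\bar u_n(\bar x)$. For $l\le N$ we
use \eqref{eq:ubar} and expand $\bar u_n$ about $\bar x$. The linear term
vanishes by symmetry, and by \eqref{eq:grad} the error is $\Op(|r|^2/(l\tau))$.
For $l>N$ the error is bounded, in the sense of $\prec$, by the mass of
$\kappa_l$, which is $O(|r|^2/(kl^2))$. After summation over $l$ the right-hand
side becomes
\[
  2\big(\psi(0)-\psi(r)\big)\bar u_n(\bar x)+\Op\big((k+|r|^2)/\tau\big).
\]
Since $u_n(x)+u_n(x')=2\bar u_n(\bar x)+\Op(k+|r|^2)$, we conclude from
\eqref{eq:psi0} that
\[
  \tfrac12\big(F_n(x,x')+F_n(x',x)\big)
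  =\psi(r)\,\bar u_n(\bar x)+\Op\big((k+|r|^2)/\tau\big).
\]
We multiply by $v^2K(y-x)K'(y-x')$, sum over $x,x'$, and expand $\bar u_n$
about $y$. The constant term is $[K,K']\bar u_n(y)$, the linear term vanishes
by \eqref{eq:odd}, and the remaining terms are $\Op(\rho^2/\tau)$.
\end{proof}

\section{Weak convergence by duality}\label{sec4}

We fix Schwartz functions $f_i,g_i$, $i=1,\dots,d$. For times $s_i<s_i'$ in
$k\Z\cap[0,T]$ we consider the random vectors
\[
  \mathbf Z^N=\big(Z^N_{s_i,s_i'}(f_i,g_i)\big)_{i=1}^d,\qquad
  \mathbf Z^\vartheta=\big(Z^\vartheta_{s_i,s_i'}(f_i,g_i)\big)_{i=1}^d .
\]
The time intervals may overlap.

\begin{assumption}\label{as:phi}
The test function $\varphi\in C^4(\R^d)$ satisfies, for some $\kappa\ge0$,
\[
  |\varphi|_\kappa:=\max_{1\le j\le4}\,\sup_{y\in\R^d}
  \frac{|\varphi^{(j)}(y)|}{(1+|y|)^\kappa}<\infty .
\]
\end{assumption}

\subsection{The rate of convergence}\label{sec4:1}

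\begin{theorem}\label{thm:main}
Let Assumptions~\ref{as:mu}, \ref{as:noise}, and~\ref{as:phi} hold. There exist
$C,c,N_0$ such that
\[
  \big|\E\varphi(\mathbf Z^N)-\E\varphi(\mathbf Z^\vartheta)\big|
  \le C|\varphi|_\kappa\frac{(\log N)^c}{N},\qquad N\ge N_0 .
\]
The constants do not depend on the times $s_i,s_i'$, and they depend on
$\varphi$ only through $\kappa$.
\end{theorem}

The theorem is derived from a comparison of two schemes, which we prove in
Subsection~\ref{sec4:2}. Objects that belong to the second scheme carry a
tilde.

\begin{proposition}\label{prop:compare}
Let two schemes satisfy Assumptions~\ref{as:mu} and~\ref{as:noise} with the
same $\vartheta$, and fix an integer $m\ge1$. Then, uniformly in the times and
in $|\varphi|_\kappa\le1$,
\[
  \E\varphi(\mathbf Z^N)-\E\varphi(\tilde{\mathbf Z}^{mN})\prec k .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
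Let $|\varphi|_\kappa\le1$ and let $\tilde{\mathbf Z}$ belong to the reference
scheme. We apply Proposition~\ref{prop:compare} with $m=2$ to $\mathbf Z^N$ and
$\tilde{\mathbf Z}^{2N}$, and then to $\tilde{\mathbf Z}^{2^jN}$ and
$\tilde{\mathbf Z}^{2^{j+1}N}$ for $j\ge1$. The errors sum to at most
$C\sum_j2^{-j}k(L+j)^c\lesssim kL^c$. It remains to show that
$\E\varphi(\tilde{\mathbf Z}^{2^jN})\to\E\varphi(\mathbf Z^\vartheta)$ as
$j\to\infty$.

For $j\ge1$ all times are even multiples of the time step. With the
normalization of Subsection~\ref{sec2:3}, our variables then differ from the
rescaled partition functions of \cite{CSZ} in two ways. They contain the noise
of the first layer, whose contribution tends to zero in $L^2$ by
\eqref{eq:second}. They also use point values of $f_i,g_i$ in place of cell
averages. As the weights are positive with mean one, this difference tends to
zero in $L^1$. For the same reason, $f_i$ and $g_i$ may be truncated to compact
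support with a uniformly small error in $L^1$. Hence \cite[Theorem~1.1]{CSZ}
gives $\tilde{\mathbf Z}^{2^jN}\to\mathbf Z^\vartheta$ in law. The summation
above, applied to the test functions $|y|^{2p}$, shows that all moments remain
bounded as $j\to\infty$. This gives uniform integrability.
\end{proof}

\begin{corollary}
Under Assumptions~\ref{as:mu} and~\ref{as:noise}, the Wasserstein distance
$W_1$ between the laws of $\mathbf Z^N$ and $\mathbf Z^\vartheta$ is at most
$CN^{-1/4}(\log N)^c$.
\end{corollary}

\begin{proof}
Mollification at scale $\epsilon$ changes a $1$-Lipschitz function by
$O(\epsilon)$ and yields $|\varphi|_0\lesssim\epsilon^{-3}$. Take
$\epsilon=N^{-1/4}$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:compare} also proves the existence of the limit without
reference to \cite{CSZ}. Fix rational times and let $N$ run through the
multiples of their common denominator. By the case $m=2$, the numbers
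$\E\varphi(\mathbf Z^{2^jN})$ have a limit $A(N)$, and
$\E\varphi(\mathbf Z^N)-A(N)\prec k$. The cases $m=N'$ and $m=N$ give
$A(N)=A(NN')=A(N')$, and the case $m=1$ shows that this number does not depend
on the scheme.
\end{remark}

\subsection{Comparison of two schemes}\label{sec4:2}
We take the two noises independent. The second scheme has time step
$\tilde k=k/m$, cell area $\tilde v$, and form $[\cdot,\cdot]^\sim$. In
$\langle\cdot,\cdot\rangle$ and $\star$ we always use the cell area of the grid
over which we sum. We fix $J(x)=h^{-2}J_1(x/h)$, where $\hat J_1$ is smooth,
real, even, supported in $\{|\omega|<\delta\}$, and $\hat J_1(0)=1$.

Let $U^i$ be the solution of the first scheme that starts from $f_i$ at time
$s_i$. Let $V^i$ be the backward solution of the second scheme,
\[
  V^i_{j-1}=\tilde P\big((1+\tilde\xi_j)V^i_j\big),\qquad
  V^i_{s_i'/\tilde k-1}=\tilde Pg_i .
\]
We join them at time $t_n$ by setting
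\[
  H^i_n=\langle U^i_n,J\star V^i_{mn-1}\rangle,\qquad s_i\le t_n\le s_i' .
\]
If $t_n=s_i'$, then $H^i_n=\langle U^i_n,\tilde PJ\star g_i\rangle$. If
$t_n=s_i$, then $H^i_n=\langle\tilde PJ\star f_i,W\rangle$ with
$W=(1+\tilde\xi_{mn})V^i_{mn}$, whereas $\tilde Z_i^{mN}=\langle f_i,W\rangle$.
Thus \eqref{eq:consistent} and Proposition~\ref{prop:moments} give
\begin{equation}\label{eq:ends}
  H^i_n-Z_i^N\prec k\quad\text{if }t_n=s_i',\qquad
  H^i_n-\tilde Z_i^{mN}\prec k\quad\text{if }t_n=s_i .
\end{equation}

For $0\le n<TN$ we call the index $i$ \emph{active} if $s_i\le t_n<s_i'$, and
we define random vectors $Y_0,Y_1$, which depend on $n$, by
\[
  (Y_0^i,Y_1^i)=
  \begin{cases}
    (\tilde Z_i^{mN},\tilde Z_i^{mN}),& t_n<s_i,\\
    (H_n^i,H_{n+1}^i),& i\text{ active},\\
    (Z_i^N,Z_i^N),& t_n\ge s_i' .
  \end{cases}
\]
Let $\tau=\tau_n\ge k/2$ be the distance from $t_n+k/2$ to the set of all
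$s_i$ and $s_i'$.

\begin{lemma}\label{lem:step}
If $|\varphi|_\kappa\le1$, then
$\E\varphi(Y_1)-\E\varphi(Y_0)\prec k^2/\tau$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
The vector $Y_1$ of one step equals the vector $Y_0$ of the next step, with at
most $2d$ exceptions. By \eqref{eq:ends}, the difference is $\Op(k)$ in the
exceptional cases, the first $Y_0$ is $\tilde{\mathbf Z}^{mN}+\Op(k)$, and the
last $Y_1$ is $\mathbf Z^N+\Op(k)$. All these vectors are $\Op(1)$. Since
$\sum_nk^2/\tau_n\lesssim kL$, the assertion follows from
Lemma~\ref{lem:step}.
\end{proof}

For the proof of Lemma~\ref{lem:step} we introduce, for $l\ge1$ and
$\theta\in[0,1]$, the kernels
\[
  K_l^0=\tilde P^lJ,\quad K_l^1=\one_{\{l>m\}}\tilde P^{l-m}PJ,\quad
  E_l=K_l^1-K_l^0,\quad K_l^\theta=K^0_l+\theta E_l .
\]

\begin{lemma}\label{lem:kernels}
For $1\le l\le mTN$ the kernels $K_l^\theta$ and $l^2E_l$ belong to
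$\K(\sqrt{lk})$. For $l\ge m$ the same holds for $l^2E_l'$, where
$E_l'=\tilde P^{l-m}(P-\tilde P^m)J$, and the moments of $E_l'$ of order at most
three vanish.
\end{lemma}

\begin{proof}
We evaluate the Fourier transforms at $\omega/\sqrt{lk}$. For $\tilde P^jJ$
with $\max(l-m,0)\le j\le l$ we obtain
$\hat J_1(\omega/\sqrt l)\,\hat{\tilde\mu}(\omega/\sqrt{ml})^j$. By the choice
of $\delta$, each derivative of this function is bounded by a polynomial times
$e^{-c|\omega|^2}$, uniformly in $l$. The operators $P$ and $l^2(P-\tilde P^m)$
contribute the factors
\[
  \hat\mu(\omega/\sqrt l)\qquad\text{and}\qquad
  l^2\big(\hat\mu(\omega/\sqrt l)-\hat{\tilde\mu}(\omega/\sqrt{ml})^m\big).
\]
By Assumption~\ref{as:mu} the last difference vanishes to fourth order at the
origin. Hence all derivatives of both factors are $O((1+|\omega|)^4)$. The
rescaled kernels are therefore bounded in the Schwartz space. Since $E_l=E_l'$
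for $l>m$ and $E_l=-K_l^0$ for $l\le m$, all assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We write $U^i=U^i_n$ and $\xi=\xi_n$, and we shift the time index of the second
scheme so that $mn-1$ becomes $0$. For active $i$ put $M_i=(s_i'-t_n)/\tilde k$.
Then $M_i\ge m$, $V^i_{M_i}=\tilde Pg_i$, and
\[
  Y_0^i=\langle U^i,J\star V^i_0\rangle,\qquad
  Y_1^i=\langle(1+\xi)U^i,PJ\star V^i_m\rangle .
\]
The field $V_l^i$ depends only on the layers $l'>l$ of $\tilde\xi$. We set
$V^i_l=0$ for $l>M_i$.

Let $Y_\theta=(1-\theta)Y_0+\theta Y_1$. This vector is affine in each single
noise variable $\xi_z$ of either scheme. The slope of each component of $Y_0$
and $Y_1$ is zero, or a cell area times the values at $z$ of a forward and a
backward solution. Each of these is obtained by running at most two schemes,
joined by $J$. Proposition~\ref{prop:moments} therefore gives
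\begin{equation}\label{eq:slope}
  Y_\theta\prec1,\qquad\partial_zY_\theta\prec k .
\end{equation}
Hence the partial derivatives $\varphi_i(Y_\theta)$, $\varphi_{ij}(Y_\theta)$,
and $\varphi_{ijr}(Y_\theta)$ are regular of size one on all sites of both
schemes. From now on $i,j,r$ run through the active indices.

\emph{Step 1: Linearization and integration by parts.} We start from
\[
  \E\varphi(Y_1)-\E\varphi(Y_0)
  =\int_0^1\sum_i\E\big[\varphi_i(Y_\theta)(Y_1^i-Y_0^i)\big]\diff\theta .
\]
For $l_0=0$ and $l_0=m$ we insert the formula
\[
  V^i_{l_0}=\tilde P^{M_i-l_0}V^i_{M_i}
  +\sum_{l>l_0}\tilde P^{l-l_0}(\tilde\xi_lV^i_l)
\]
and obtain
\[
  Y_1^i-Y_0^i=\langle\xi U^i,PJ\star V^i_m\rangle
  +\sum_{l\ge1}\langle E_l\star U^i,\tilde\xi_lV^i_l\rangle
  +\langle U^i,E'_{M_i}\star\tilde Pg_i\rangle .
\]
By Lemma~\ref{lem:kernels}, \eqref{eq:poisson}, and Taylor's formula,
$|E'_{M_i}\star\tilde Pg_i|\lesssim M_i^{-2}(M_ik)^2=k^2$. Thus
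\begin{equation}\label{eq:decomp}
  Y_1^i-Y_0^i=\sum_z\xi_z\Phi_z^i+\Op(k^2).
\end{equation}
Here $z$ runs through the sites $x$ of layer $n$ of the first scheme and the
sites $(l,y)$, $l\ge1$, of the second scheme, and
\begin{align*}
  \Phi^i_x&=v\,U^i(x)\,(PJ\star V_m^i)(x)\prec kw(x),\\
  \Phi^i_{(l,y)}&=\tilde v\,(E_l\star U^i)(y)\,V_l^i(y)\prec kl^{-2}w(y).
\end{align*}
The variable $\Phi_z^i$ does not depend on $\xi_z$, and
$\sum_z\|\Phi^i_z\|_p\prec1$. If $\tau=k/2$, then Lemma~\ref{lem:dual} already
gives the assertion.

Let now $\tau\ge3k/2$ and $l_*=\lfloor m\tau/k\rfloor$, so that
$m\le l_*<M_i$. By Lemma~\ref{lem:dual} the sites with $l>l_*$ contribute
$\Op(k/l_*)=\Op(k^2/\tau)$. The inactive components of $Y_\theta$ do not depend
on the remaining sites. At such a site, Taylor's formula in $\xi_z$ and
\eqref{eq:slope} give
\begin{equation}\label{eq:ibp}
  \E\big[\varphi_i(Y_\theta)\xi_z\Phi_z^i\big]
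  =\E[\xi_z^2]\sum_j
   \E\big[\varphi_{ij}(Y_\theta)\,\partial_zY_\theta^j\,\Phi_z^i\big]
  +\Op\big(k^2\|\Phi_z^i\|_2\big),
\end{equation}
and these errors sum to $\Op(k^2)$.

\emph{Step 2: The slopes.} We have $\partial_xY^j_\theta=\theta\Phi_x^j$ and
\[
  \partial_{(l,y)}Y_\theta^j
  =\tilde v\big((1-\theta)X^0_l+\theta X^1_l\big)(y)\,V_l^j(y).
\]
Here $X^0$ and $X^1$ solve the second scheme forward in time from
\[
  X^0_1=\tilde PJ\star U^j,\qquad
  X^1_{m+1}=\tilde PPJ\star\big((1+\xi)U^j\big),
\]
and $X^1_l=0$ for $l\le m$. The difference $X^0_l-K^0_l\star U^j$ is the sum of
the terms $\tilde P^{l-l'}(\tilde\xi_{l'}X^0_{l'})$ with $1\le l'<l$. The same
holds for $X^1$, with the additional term $K^1_l\star(\xi U^j)$. On all layers
that occur in these terms, the variable
$\varphi_{ij}(Y_\theta)V_l^j(y)\Phi^i_{(l,y)}$ is regular of size
$kl^{-2}w(y)$. By Lemma~\ref{lem:dual} we may therefore replace
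$(1-\theta)X_l^0+\theta X_l^1$ by $K^\theta_l\star U^j$ in \eqref{eq:ibp}, with
a total error
\[
  \prec\sum_{l\le l_*}\sum_y\tilde v\cdot kl^{-2}w(y)\cdot lk\prec k^2 .
\]
We have shown that
\begin{equation}\label{eq:I+II}
  \sum_i\E\big[\varphi_i(Y_\theta)(Y_1^i-Y_0^i)\big]
  =\theta\sigma^2v\,I(\theta)
  +\tilde\sigma^2\tilde v\sum_{l=1}^{l_*}I_l(\theta)+\Op(k^2/\tau),
\end{equation}
where
\begin{align*}
  I(\theta)&=\sum_{i,j}\E\big[\varphi_{ij}(Y_\theta)
   \big\langle U^iU^j,(PJ\star V^i_m)(PJ\star V^j_m)\big\rangle\big],\\
  I_l(\theta)&=\sum_{i,j}\E\big[\varphi_{ij}(Y_\theta)
   \big\langle(E_l\star U^i)(K^\theta_l\star U^j),V^i_lV^j_l\big\rangle\big].
\end{align*}

\emph{Step 3: Expansion of the products.} Define
\[
  \Xi(\theta)=\sum_{i,j}\E\big[\varphi_{ij}(Y_\theta)\,\mathcal C^{ij}\big],
  \qquad
  \mathcal C^{ij}=\int_{\R^2}J\star(U^iU^j)\;J\star(V^i_0V^j_0)\diff y\prec1 .
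\]
By \eqref{eq:poisson} the integral equals the weighted sum of the integrand
over any of our grids.

In $I(\theta)$ the variable $\varphi_{ij}(Y_\theta)U^i(x)U^j(x)$ is regular of
size $w(x)$ on the sites of the second scheme. We apply
Theorem~\ref{thm:product}~(ii) to $V^i,V^j$ at the index $m$, and then part (i)
to pass from $m$ to $0$. The elapsed time is at least $\tau-k/2\ge2\tau/3$, and
hence
\begin{equation}\label{eq:I}
  I(\theta)=[PJ,PJ]^\sim\,\Xi(\theta)+\Op(k/\tau).
\end{equation}

In $I_l(\theta)$ the variable $\varphi_{ij}(Y_\theta)V^i_l(y)V^j_l(y)$ is
symmetric in $i,j$ and regular of size $w(y)$ on the sites of the first scheme.
By part (ii) and Lemma~\ref{lem:kernels} we may replace
$(E_l\star U^i)(K_l^\theta\star U^j)$ by $[E_l,K_l^\theta]\,J\star(U^iU^j)$,
with an error $\Op(l^{-2}\cdot lk/\tau)$. We then apply part (i) to $V^i,V^j$,
with the test variable $\varphi_{ij}(Y_\theta)\,J\star(U^iU^j)(y)$, to pass
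from $l$ to $0$. As $|[E_l,K_l^\theta]|\lesssim l^{-2}$, the error is of the
same order. Thus
\begin{equation}\label{eq:II}
  I_l(\theta)=[E_l,K_l^\theta]\,\Xi(\theta)+\Op\big(k/(l\tau)\big).
\end{equation}

\emph{Step 4: The bound $\Xi'(\theta)\prec k$.} We have
\begin{gather*}
  \Xi'(\theta)=\sum_{i,j,r}
  \E\big[\varphi_{ijr}(Y_\theta)\,\mathcal C^{ij}\,(Y_1^r-Y_0^r)\big],\\
  \mathcal C^{ij}=\big\langle(J*J)\star(U^iU^j),V_0^iV_0^j\big\rangle .
\end{gather*}
Fix $i,j,r$ and a grid point $y$, and put
\[
  G=\varphi_{ijr}(Y_\theta)\,(J*J)\star(U^iU^j)(y),\qquad
  \Pi=V_0^i(y)V_0^j(y).
\]
By \eqref{eq:decomp} it suffices to show that
$\sum_z\E[G\Pi\xi_z\Phi^r_z]\prec kw(y)$. As in Lemma~\ref{lem:dual},
\[
  \E[G\Pi\xi_z\Phi^r_z]
  =\E\big[(D_zG)\Pi^z\xi_z\Phi^r_z\big]+\E\big[G(D_z\Pi)\xi_z\Phi^r_z\big].
\]
The variable $G$ is regular of size $w(y)$ on the sites in \eqref{eq:decomp},
so that the first terms sum to $\Op(kw(y))$. The second term vanishes at the
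sites of the first scheme. For $z=(l,y')$ we use
\begin{gather*}
  D_z\Pi=\big(V_0^iD_zV_0^j+V_0^jD_zV_0^i-D_zV_0^i\,D_zV_0^j\big)(y),\\
  D_zV_0^i(y)=S_l(y,y')(\xi_z-\xi_z')V_l^i(y'),
\end{gather*}
where $S_l$ is the kernel of
$\tilde P(1+\tilde\xi_1)\tilde P\cdots(1+\tilde\xi_{l-1})\tilde P$. For fixed
$l$, the sum of $(D_z\Pi)\xi_z\Phi_z^r$ over $y'$ thus consists of three terms.
Up to a factor $\Op(1)$, each has one of the forms
\[
  \sum_{y'}S_l(y,y')X(y'),\qquad\sum_{y'}S_l(y,y')^2X(y'),
\]
with a field $X(y')\prec kl^{-2}$ that is independent of $S_l$. The first form
is $\Op(kl^{-2})$ by Proposition~\ref{prop:moments}. Applied to independent
random signs $\varepsilon(y')$, the same proposition gives
\[
  \Big\|\sum_{y'}S_l(y,y')^2\Big\|_p
  \le\Big\|\sum_{y'}S_l(y,y')\varepsilon(y')\Big\|_{2p}^2\prec1 .
\]
By Minkowski's inequality, conditionally on $S_l$, the second form is also
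$\Op(kl^{-2})$. Summation over $l$ proves the bound.

\emph{Step 5: Cancellation.} We insert \eqref{eq:I} and \eqref{eq:II} into
\eqref{eq:I+II}. The coefficient of $\Xi(\theta)$ is $O(k)$, so that by Step~4
we may replace $\Xi(\theta)$ by $\Xi(0)$. We integrate over $\theta$, using
\[
  2\int_0^1[E_l,K_l^\theta]\diff\theta
  =[K_l^1,K_l^1]-[K_l^0,K_l^0]=O(l^{-2}).
\]
This bound holds for all $l\ge1$, since the estimates in the proof of
Lemma~\ref{lem:kernels} do not use $l\le mTN$. We then insert the factors
$e^{-\lambda k}$ and $e^{-\lambda l\tilde k}$ and extend the sum to all $l$.
This costs $O(k^2L+k/l_*)$ in the coefficient, and we obtain
\[
  \E\varphi(Y_1)-\E\varphi(Y_0)=\tfrac12\,\Xi(0)\,\mathcal D+\Op(k^2/\tau),
\]
where
\[
  \mathcal D=\sigma^2ve^{-\lambda k}[PJ,PJ]^\sim
  +\tilde\sigma^2\tilde v\sum_{l\ge1}e^{-\lambda l\tilde k}
   \big([K_l^1,K_l^1]-[K_l^0,K_l^0]\big).
\]
Recall that $\alpha=e^{-\lambda k}\hat\mu(h\omega)^2$ and
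$\tilde\alpha=e^{-\lambda\tilde k}\hat{\tilde\mu}(\tilde h\omega)^2$, with the
same $\lambda$. Hence $e^{-\lambda k}(\widehat{PJ})^2=\alpha\hat J^2$ and
\[
  \sum_{l\ge1}e^{-\lambda l\tilde k}\big((\hat K_l^1)^2-(\hat K_l^0)^2\big)
  =\hat J^2\Big(\alpha\sum_{l>m}\tilde\alpha^{l-m}
   -\sum_{l\ge1}\tilde\alpha^l\Big)
  =\hat J^2(\alpha-1)\frac{\tilde\alpha}{1-\tilde\alpha}.
\]
By \eqref{eq:form} we conclude that
\[
  \mathcal D=\frac{\sigma^2v\,\tilde\sigma^2\tilde v}{(2\pi)^2}
  \int_{\R^2}\hat J^2\,\frac{\tilde\alpha}{1-\tilde\alpha}
  \Big(\alpha+\frac{\alpha}{1-\alpha}(\alpha-1)\Big)\diff\omega=0 .
\]
This completes the proof.
\end{proof}

\subsection{Optimality}\label{sec4:3}
In this subsection $f(x)=g(x)=e^{-|x|^2}$, $Z^N=Z^N_{0,1}(f,g)$, and
$Z^\vartheta=Z^\vartheta_{0,1}(f,g)$.

\begin{proposition}\label{prop:lower}
Let Assumption~\ref{as:mu} hold.
\begin{enumerate}[\upshape(i)]
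\item Let $\chi_0,\chi_1$ be bounded and centered with variance one and
$\E\chi_j^3=j$. Let $Z^{N,j}$ be computed with noise distributed as
$\sigma\chi_j$, where $\sigma^{-2}=R_N-c_\mu\vartheta$. Then
\[
  \E(Z^{N,1})^3-\E(Z^{N,0})^3\gtrsim N^{-1}(\log N)^{5/2}.
\]
\item If $\sigma^{-2}=R_N-c_\mu\vartheta+\eta_N$ with $|\eta_N|\le1$, then
\[
  \big|\E(Z^N)^2-\E(Z^\vartheta)^2\big|\ge C^{-1}|\eta_N|-CN^{-1}(\log N)^c .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The slope of $Z^N$ in $\xi_n(x)$ is $vU_n(x)V_n(x)$, where the forward solution
$U_n$ and the backward solution $V_n$ are independent. We claim that, for
$\sigma^{-2}=R_N+O(1)$,
\begin{equation}\label{eq:lower}
  \E U_n(x)^2\gtrsim L,\quad\E V_n(x)^2\gtrsim L,\qquad
  \tfrac13\le t_n\le\tfrac23,\ |x|\le1 .
\end{equation}
The functions $P^jf$, $j\le N$, are uniformly bounded below on any fixed ball.
By the identity in \eqref{eq:second}, the last bound of
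Lemma~\ref{lem:renewal}, and Chebyshev's inequality, both moments are at least
a constant times
\[
  \sum_{l\le n'}b_l=\sum_{j\ge0}(\sigma^2R_{n'})^j\,
  \mathbf P(l_1+\dots+l_j\le n'),\qquad n'=\lfloor N/4\rfloor .
\]
Here the $l_i$ are independent with law $q_l(0)/R_{n'}$ on $\{1,\dots,n'\}$.
Their mean is $O(n'/L)$, and $\sigma^2R_{n'}=1+O(1/L)$. By Markov's inequality
the terms with $j\le\epsilon L$ are bounded below, if $\epsilon>0$ is small.
This proves \eqref{eq:lower}, and the number of sites in \eqref{eq:lower} is of
order $k^{-2}$.

For fixed $\sigma$, the third moment of $Z^N$ is a polynomial in $\E\xi_z^3$
with nonnegative coefficients. Its linear coefficient is
$v^3\sum_{n,x}\E U_n(x)^3\,\E V_n(x)^3$, computed with the noise
$\sigma\chi_0$. For large $N$ these solutions are positive with mean at most
one, so that $\E U^3\ge(\E U^2)^2$, and likewise for $V$. By \eqref{eq:lower}
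the difference in (i) is $\gtrsim\sigma^3k^3k^{-2}L^4\gtrsim kL^{5/2}$.

The second moment of $Z^N$ depends on the noise only through $\sigma^2$. Its
derivative with respect to $\sigma^2$ is
$v^2\sum_{n,x}\E U_n(x)^2\,\E V_n(x)^2\gtrsim L^2$. The term $\eta_N$ changes
$\sigma^2$ by an amount of order $|\eta_N|/L^2$. Now (ii) follows from
Theorem~\ref{thm:main}, applied with $\eta_N=0$.
\end{proof}

By (i), for every $\mu$ the bound of Theorem~\ref{thm:main} fails with
$c<\frac52$ for at least one of two admissible noises. We have not determined
the best value of $c$. Concerning (ii), write $R_N=c_\mu(L+c_0)+O(k)$. The
choice $\sigma^2=(1+\vartheta/L)/R_N$ then gives
\[
  \eta_N=c_\mu\frac{\vartheta(\vartheta-c_0)}{L+\vartheta}+O(k),
\]
and its weak error is at least of order $1/\log N$ unless
$\vartheta\in\{0,c_0\}$.

\section{Approximation by the finite element method}\label{sec5}

Consider continuous piecewise linear finite elements with lumped mass on the
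uniform triangulation of $\R^2$ by right triangles with vertices in $h_0\Z^2$.
Let $k=\nu h_0^2$ with a fixed $\nu>0$. The discrete counterpart $A_h$ of
$-\frac12\Delta$ is the five point operator, and $kA_h$ has the symbol
$\nu a(h_0\omega)$, where $a(\omega)=2-\cos\omega_1-\cos\omega_2$. The
semi-implicit Euler-Maruyama method for \eqref{eq:SHE} reads
\begin{equation}\label{eq:fem}
  U_{n+1}+kA_hU_{n+1}=U_n+\beta\,U_n\,\Delta W_n .
\end{equation}
Here $h_0^2\Delta W_n(x)$ is the integral of the white noise over the product
of $[t_n,t_{n+1})$ and the square with center $x$ and side $h_0$.

This is \eqref{eq:scheme} with $P=(I+kA_h)^{-1}$ and Gaussian noise of variance
$\sigma^2=\nu\beta^2$. The measure $\mu$ has the characteristic function
$(1+\nu a(\omega/\sqrt\nu))^{-1}$. It is the law of a simple random walk on
$\Lambda=\nu^{-1/2}\Z^2$ after a geometric number of steps, and it satisfies
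Assumption~\ref{as:mu} with $c_\mu=1/(4\pi\nu)$. Theorem~\ref{thm:main}
therefore takes the following form.

\begin{corollary}
Let $\varphi$ satisfy Assumption~\ref{as:phi} and let $\mathbf Z^N$ be computed
by \eqref{eq:fem} with
\[
  \frac1{\beta^2}=\frac{\nu}{(2\pi)^2}\sum_{l=1}^N\int_{[-\pi,\pi]^2}
  \frac{\mathrm d\omega}{(1+\nu a(\omega))^{2l}}-\frac{\vartheta}{4\pi}.
\]
Then, for all sufficiently large $N$,
\[
  \big|\E\varphi(\mathbf Z^N)-\E\varphi(\mathbf Z^\vartheta)\big|
  \le C\big(h_0^2+k\big)|\log k|^c .
\]
\end{corollary}

Assumption~\ref{as:mu} holds in the same way for the exponential integrator
$P=e^{-kA_h}$ and, if $\nu\le\frac12$, for the explicit method $P=I-kA_h$. For
$\nu=\frac12$ the latter is the simple random walk. Let $\chi$ be centered with
variance one and with finite exponential moments near the origin, and let
$1+\xi_z$ be distributed as $e^{\beta\chi}/\E e^{\beta\chi}$. Then $Z^N$ is the
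averaged partition function of the directed polymer with disorder $\chi$. Since
$\beta^{-1}(e^{\beta\chi}/\E e^{\beta\chi}-1)\to\chi$ in every $L^p$ as
$\beta\to0$, Assumption~\ref{as:noise}~(i) holds. Thus the polymer converges to
the stochastic heat flow with the rate $N^{-1}(\log N)^c$, if its inverse
temperature is chosen such that
\[
  \frac{\E e^{2\beta\chi}}{(\E e^{\beta\chi})^2}-1=\frac1{R_N-\vartheta/\pi}.
\]

\begin{thebibliography}{99}

\bibitem{AGHH} S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn, and H.~Holden,
\emph{Solvable Models in Quantum Mechanics}, Springer, 1988.

\bibitem{AKL} A.~Andersson, R.~Kruse, and S.~Larsson, \emph{Duality in refined
Sobolev-Malliavin spaces and weak approximation of SPDE}, Stoch. Partial
Differ. Equ. Anal. Comput. \textbf{4} (2016), 113--149.

\bibitem{BC} L.~Bertini and N.~Cancrini, \emph{The two-dimensional stochastic
heat equation: renormalizing a multiplicative noise}, J. Phys. A \textbf{31}
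(1998), 615--622.

\bibitem{BR} R.~N.~Bhattacharya and R.~Ranga Rao, \emph{Normal Approximation
and Asymptotic Expansions}, Wiley, 1976.

\bibitem{BP} E.~Braaten and L.~Platter, \emph{Exact relations for a strongly
interacting Fermi gas from the operator product expansion}, Phys. Rev. Lett.
\textbf{100} (2008), 205301.

\bibitem{BD} C.-E.~Br\'ehier and A.~Debussche, \emph{Kolmogorov equations and
weak order analysis for SPDEs with nonlinear diffusion coefficient}, J. Math.
Pures Appl. \textbf{119} (2018), 193--254.

\bibitem{CD} F.~Caravenna and A.~Donadini, \emph{Enhanced noise sensitivity, 2D
directed polymers and Stochastic Heat Flow}, arXiv:2507.10379.

\bibitem{CSZ19} F.~Caravenna, R.~Sun, and N.~Zygouras, \emph{On the moments of
the $(2+1)$-dimensional directed polymer and stochastic heat equation in the
critical window}, Comm. Math. Phys. \textbf{372} (2019), 385--440.

\bibitem{CSZ} F.~Caravenna, R.~Sun, and N.~Zygouras, \emph{The critical 2d
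Stochastic Heat Flow}, Invent. Math. \textbf{233} (2023), 325--460.

\bibitem{CKL} E.~Cl\'ement, A.~Kohatsu-Higa, and D.~Lamberton, \emph{A duality
approach for the weak approximation of stochastic differential equations}, Ann.
Appl. Probab. \textbf{16} (2006), 1124--1154.

\bibitem{CJK} D.~Conus, A.~Jentzen, and R.~Kurniawan, \emph{Weak convergence
rates of spectral Galerkin approximations for SPDEs with nonlinear diffusion
coefficients}, Ann. Appl. Probab. \textbf{29} (2019), 653--716.

\bibitem{CN} C.~Cosco and S.~Nakajima, \emph{High moments of 2d directed
polymers up to quasi-criticality}, arXiv:2503.17232.

\bibitem{CNZ} C.~Cosco, S.~Nakajima, and O.~Zeitouni, \emph{Maximum of the
two-dimensional directed polymer in the critical window}, arXiv:2610.41989.

\bibitem{CZ} C.~Cosco and O.~Zeitouni, \emph{Moments of partition functions of
2D Gaussian polymers in the weak disorder regime I}, arXiv:2112.03767.

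\bibitem{Deb} A.~Debussche, \emph{Weak approximation of stochastic partial
differential equations: the nonlinear case}, Math. Comp. \textbf{80} (2011),
89--117.

\bibitem{DHP} H.~Drillick, J.~Hou, and S.~Parekh, \emph{A universality result
for the critical 2d stochastic heat flow}, arXiv:2609.15832.

\bibitem{GQT} Y.~Gu, J.~Quastel, and L.-C.~Tsai, \emph{Moments of the 2D SHE at
criticality}, Probab. Math. Phys. \textbf{2} (2021), 179--219.

\bibitem{GT} Y.~Gu and L.-C.~Tsai, \emph{Stochastic heat flow is a black
noise}, arXiv:2506.16484.

\bibitem{Kruse} R.~Kruse, \emph{Strong and Weak Approximation of Semilinear
Stochastic Evolution Equations}, Lecture Notes in Math. 2093, Springer, 2014.

\bibitem{LZ} Z.~Liu and N.~Zygouras, \emph{On the moments of the mass of
shrinking balls under the Critical 2d Stochastic Heat Flow}, arXiv:2410.14601.

\bibitem{Sur} S.~Surendranath, \emph{Continuous-time directed polymers to the
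Critical SHF via moments}, arXiv:2608.11603.

\bibitem{Tsai} L.-C.~Tsai, \emph{Stochastic heat flow by moments},
arXiv:2410.14657.

\end{thebibliography}

\end{document}
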